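\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\title[Natural operations on generic actions]{The only natural operations on generic measure preserving transformations and isometries are words}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\U}{\mathbb U}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Iso}{{\rm Iso}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\ku}{\mathcal}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\begin{abstract}
The generic measure preserving transformation has roots of all orders, lies on a flow, and has many factors and self-joinings. We show that none of this structure can be singled out by a rule. Every Baire measurable, conjugation equivariant choice of a coupling is generically a fixed mixture of products of off-diagonal measures. The same holds for actions of amenable groups, free groups and surface groups.

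It follows that the only natural operations on generic tuples of transformations are word maps. We also obtain an analogue of the first part of Martin's conjecture: if $f$ is any Baire measurable map respecting isomorphism, then generically either $f(T)$ is disjoint from $T$, or $T$ is a factor of a self-joining of $f(T)$.

For the Urysohn metric space, we prove that every countable group is exactly the group of natural operations on its generic isometric actions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a standard atomless probability space $(X,\mu)$. Its automorphism group $\Aut(\mu)$ is Polish in the weak topology, where $g_m\to g$ means that $\mu(g_mA\triangle gA)\to0$ for every Borel set $A$. If $G$ is a Polish group and $\Gamma$ a countable group, the homomorphisms from $\Gamma$ to $G$ form a closed subset $\Hom(\Gamma,G)$ of $G^\Gamma$, on which $G$ acts by conjugation. Thus $\Hom(\Z,G)=G$ and $\Hom(F_n,G)=G^n$. A property holds for the {\em generic} point of such a space if it holds on a comeagre set.

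The generic element of $\Aut(\mu)$ has a great deal of structure. J. King \cite{king} showed that it has roots of all orders, T. de la Rue and J. de Sam Lazaro \cite{rue} that it lies on a flow, and O. Ageev \cite{ageev} that it has non-trivial proper factors. Its centraliser is a large abelian group, on which see S. Solecki \cite{solecki}. C. Rosendal \cite{rosendal} found roots and ad\`elic one-parameter subgroups for the generic measure preserving homeomorphism of Cantor space and the generic isometry of the rational Urysohn space, and suggested that this might be the beginning of a Lie theory.

In a Lie group, the logarithm and the operations derived from it are given by rules that commute with conjugation. The theorems just quoted give no such rules, and one would like to know whether any exist. Call a map between Polish $G$-spaces {\em natural} if it is defined on an invariant comeagre set, is Baire measurable, and is $G$-equivariant. Word maps $G^n\to G$ are natural, and some groups have many other natural operations. The unitary group has the whole Borel functional calculus, including a square root. The two groups just mentioned from \cite{rosendal} have the powers $g\mapsto g^z$ with $z\in\hat\Z$.

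Our first aim is to show that $\Aut(\mu)$ has nothing beyond the obvious. Transformations, factors and self-joinings are all described by {\em couplings}, that is, by measures on $X^k$ with marginals $\mu$, so we classify the natural maps with values in the couplings. For a single transformation and $k=2$, the answer is that any such map $J$ has the form
$$
J(T)=\sum_{n\in\Z}p_n\,({\rm id}\times T^n)_*\mu\;+\;p_\infty\,\mu\times\mu
$$
for generic $T$, with weights that do not depend on $T$. Theorem \ref{main} gives the corresponding formula for all $k$ and for all strongly treeable groups, a class containing the amenable groups, the free groups and the surface groups. In the language of D. Rudolph \cite{rudolph2}, the generic action has minimal self-joinings of all orders as far as natural constructions can tell. In particular, {\em every natural map $\Aut(\mu)^n\to\Aut(\mu)$ agrees with a word map on a comeagre set}.

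The theorem also controls constructions that are merely well defined up to isomorphism. Suppose $f\colon\Aut(\mu)\to\Aut(\mu)$ is Baire measurable and sends isomorphic transformations to isomorphic ones. We prove in Theorem \ref{martin} that {\em either $f(T)$ is disjoint from $T$ for generic $T$, or $T$ is a factor of a countable self-joining of $f(T)$ for generic $T$}. Moreover, no such $f$ can generically produce a proper root of $T$, or a factor not isomorphic to $T$. These statements have the shape of the first part of Martin's conjecture on Turing invariant functions and of its regressive case, proved by T. Slaman and J. Steel \cite{slaman}.

The closest earlier results that we know of are of two kinds. A. del Junco \cite{junco} showed that the generic transformation is disjoint from any fixed one, and M. Foreman and B. Weiss \cite{foreman} that its invariants in countable structures are generically constant. Rudolph \cite{rudolph1} showed that the second centraliser of a Bernoulli shift consists of its powers, which determines the possible values of an equivariant map at that one point. Symmetry at a point is not enough for us. The second centraliser of the generic transformation is uncountable, and the centraliser of the generic pair is trivial \cite{prasad}, so without measurability there are a great many equivariant maps.

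\

Our second aim concerns the {\em Urysohn metric space} $\U$, whose isometry group $\Iso(\U)$ is Polish under pointwise convergence. For recent work on its generic elements, see R. Carroy and J. Melleray \cite{carroy}. Here no hypothesis on the acting group is needed. We prove in Theorem \ref{isometries} that, {\em for every countable group $\Gamma$, every natural map $\Hom(\Gamma,\Iso(\U))\to\Iso(\U)$ is generically evaluation at an element of $\Gamma$}.

\

In the last section we read these results as a duality that recovers a group from its generic actions. We deduce that there is no natural addition of rational one-parameter subgroups in $\Aut(\mu)$ or $\Iso(\U)$, and we list what remains open.

\section{Natural couplings of generic actions}

\subsection{Couplings and patterns}
Write $\ku A(\Gamma)=\Hom(\Gamma,\Aut(\mu))$. We use two standard facts, valid for every countable $\Gamma$ (see \cite[\S10]{kechris}): the generic action is free, and $\ku A(\Gamma)$ has a dense conjugacy class. By the second, an invariant Baire measurable function from $\ku A(\Gamma)$ to a Polish space is generically constant.

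A free action is {\em treeable} if there is an acyclic Borel graph whose connected components are almost surely the orbits. The group $\Gamma$ is {\em strongly treeable} if all its free probability measure preserving actions are treeable. Amenable groups are strongly treeable by D. Ornstein and B. Weiss \cite{ornstein}, and surface groups by C. Conley, D. Gaboriau, A. Marks and R. Tucker-Drob \cite{conley}. Free products of strongly treeable groups are strongly treeable, as one sees by taking the union of the treeings.

Let $\ku C_k$ be the set of probability measures on $X^k$ all of whose marginals are $\mu$. It is compact and metrisable in the topology generated by the maps $\lambda\mapsto\lambda(A_1\times\cdots\times A_k)$, and $\Aut(\mu)$ acts on it continuously and diagonally.

A {\em pattern} $\tau$ consists of a partition of $\{1,\ldots,k\}$ into blocks, together with elements $\gamma_1,\ldots,\gamma_k\in\Gamma$ such that $\gamma_j=e$ whenever $j$ is the least element of its block. For $\alpha\in\ku A(\Gamma)$, define $\Delta_\tau(\alpha)\in\ku C_k$ by
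$$
\Delta_\tau(\alpha)(A_1\times\cdots\times A_k)=\prod_{B\text{ a block}}\mu\Big(\bigcap_{j\in B}\alpha(\gamma_j)\inv A_j\Big).
$$
So we choose an independent point $x_B$ for each block and put $x_j=\alpha(\gamma_j)x_B$ for $j\in B$. There are countably many patterns, and each map $\Delta_\tau$ is continuous and equivariant. If $\alpha$ is free, then $\tau$ can almost surely be read off from $(x_1,\ldots,x_k)$, so the measures $\Delta_\tau(\alpha)$ are mutually singular.

\begin{thm}\label{main}
Let $\Gamma$ be a strongly treeable countable group and let $J\colon\ku A(\Gamma)\to\ku C_k$ be natural. Then there is a unique probability vector $(p_\tau)$, indexed by the patterns, such that
$$
J(\alpha)=\sum_\tau p_\tau\,\Delta_\tau(\alpha)
$$
for generic $\alpha$.
\end{thm}

Notice that $J(\alpha)$ is not assumed to be invariant under $\alpha$.

The proof is modelled on the classical device of painting independent names onto the columns of a Rohlin tower. We cut a large action into almost invariant pieces and use an independent copy of $\alpha$ on each piece. Continuity of $J$ at $\alpha$ prevents $J$ from noticing this, while the cutting destroys all correlations except those along orbits. We treat the two ingredients in turn.

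\subsection{Approximate factor maps}
Let $J$ be natural. Giving it the value $\mu^k$ outside its domain, we may assume it is defined everywhere. Fix a comeagre Borel set $D\subseteq\ku A(\Gamma)$ such that $J|_D$ is continuous.

\begin{lemme}\label{approximate}
Let $\alpha\in D$, realised as a Borel action on $X$, and let $\ku B$ be a countable $\alpha$-invariant algebra generating the Borel sets. Let $\beta$ be a measure preserving action of $\Gamma$ on a standard atomless probability space $(W,\nu)$. Then there is a probability measure $\lambda$ on $W^k$, with all marginals $\nu$, that has the following property. Whenever $Q_m\colon W\to X$ are Borel maps such that
\begin{itemize}
\item[(i)] $\nu(Q_m\inv A)\to\mu(A)$ for all $A\in\ku B$,
\item[(ii)] $\nu\{w\mid Q_m(\beta(\gamma)w)\neq\alpha(\gamma)Q_m(w)\}\to0$ for all $\gamma\in\Gamma$,
\end{itemize}
we have, for all $A_1,\ldots,A_k\in\ku B$,
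$$
\lambda(Q_m\inv A_1\times\cdots\times Q_m\inv A_k)\longrightarrow J(\alpha)(A_1\times\cdots\times A_k).
$$
\end{lemme}

\begin{proof}
Let $R\subseteq\ku A(\Gamma)\times\ku C_k$ consist of the pairs $(\beta',\lambda')$ such that $U\cap J\inv(N)$ is non-meagre for all neighbourhoods $U$ of $\beta'$ and $N$ of $\lambda'$. Then $R$ is closed, and it is invariant because $J$ is equivariant. Its section over any $\beta'$ is non-empty. For otherwise finitely many of the sets $N$ witnessing this would cover $\ku C_k$, and the intersection of the corresponding sets $U$ would be meagre. Its section over $\alpha$ is $\{J(\alpha)\}$, since $J|_D$ is continuous and $D$ is comeagre.

Identify $(W,\nu)$ with $(X,\mu)$ and pick $\lambda$ with $(\beta,\lambda)\in R$. Suppose the $Q_m$ are given. By (i), the distribution of the preimage of any finite partition in $\ku B$ converges to that of the partition itself. So, diagonalising, we can find $g_m\in\Aut(\mu)$ with
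$$
\mu(g_mQ_m\inv A\,\triangle\, A)\to0\qquad\text{for all }A\in\ku B.
$$
Write $\approx$ for equality up to a set whose measure tends to $0$. By (ii),
$$
g_m\beta(\gamma)g_m\inv A\approx g_m\beta(\gamma)Q_m\inv A\approx g_mQ_m\inv\alpha(\gamma)A\approx\alpha(\gamma)A.
$$
Thus $g_m\beta g_m\inv\to\alpha$. Since $(g_m\beta g_m\inv,g_m\cdot\lambda)\in R$, every accumulation point of $(g_m\cdot\lambda)$ equals $J(\alpha)$, and so $g_m\cdot\lambda\to J(\alpha)$. Finally, $g_m\inv A_j\approx Q_m\inv A_j$ and the marginals of $\lambda$ are $\nu$, which gives the conclusion.
\end{proof}

\subsection{Cutting treeable actions}
We want almost invariant partitions that separate points in different orbits. For $\Z$ they are provided by Rohlin's Lemma. In general we have to pass to an extension. The use of double covers for this purpose is inspired by the wall structures of G. Arzhantseva, E. Guentner and J. \v Spakula \cite{arzhantseva}.

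\begin{prop}\label{cutting}
Suppose $\Gamma$ acts freely, treeably and preserving the measure on a standard probability space $Y$. After discarding an invariant null set from $Y$, there is a measure preserving extension $\rho\colon(W,\nu)\to Y$ with the following property. For every Borel probability measure $\kappa$ on $W^2$, finite $F\subseteq\Gamma$ and $\eps>0$, there is a Borel map $s$ from $W$ to a finite set such that
\begin{itemize}
\item[(1)] $\nu\{w\mid s(\gamma w)\neq s(w)\text{ for some }\gamma\in F\}<\eps$,
\item[(2)] $\kappa\{(w,w')\mid \rho w'\notin\Gamma\rho w\text{ and }s(w)=s(w')\}<\eps$.
\end{itemize}
\end{prop}

\begin{proof}
Orient the treeing, and find $\gamma_1,\gamma_2,\ldots\in\Gamma$ and Borel sets $D_1,D_2,\ldots\subseteq Y$ such that the oriented edges are the pairs $(y,\gamma_iy)$ with $y\in D_i$, each occurring once. We call $i$ the {\em type} of such an edge. Let $\ku D$ be a countable invariant algebra of Borel sets that separates the points of $Y$ and contains every $D_i$.

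Let $I$ be the set of pairs $(i,C)$ with $C\in\ku D$ and $C\subseteq D_i$. For $(i,C)\in I$, let $c_{i,C}(\gamma,y)\in\Z/2$ be the parity of the number of edges $(z,\gamma_iz)$, $z\in C$, on the geodesic from $y$ to $\gamma y$. Since the orbits are trees, this is a cocycle. Put $W=Y\times(\Z/2)^I$, with the product measure and the action
$$
\gamma(y,u)=\big(\gamma y,\;u+(c_{i,C}(\gamma,y))_{(i,C)\in I}\big).
$$
The treeing lifts to $W$. The coordinate $u_{i,C}\colon W\to\Z/2$ changes its value exactly across the edges of type $i$ that start over $C$.

Now fix $\kappa$, $F$ and $0<\eps<1$, and put $\delta=\eps/5$. We choose the following in order.
\begin{itemize}
\item An integer $r\geq1$ with $(2/3)^r<\delta$.
\item Integers $n,L\geq1$ and a set $W_0\subseteq W$ of measure $>1-\delta$ such that, for $w\in W_0$ and $\gamma\in F$, the geodesic from $w$ to $\gamma w$ has length $\leq L$ and uses only edges of types $\leq n$.
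\item A number $0<\theta<1/2$ with $r|F|L\theta<\delta$, and an integer $\ell$ with $(1-2\theta)^\ell<1/3$.
\end{itemize}
Let $K$ be the finite set of products of at most $\ell$ of the elements $\gamma_1^{\pm1},\ldots,\gamma_n^{\pm1}$, including the empty product. Given a finite partition $\ku P_0\subseteq\ku D$ of $Y$, call $(w,w')$ {\em distant} if $\gamma\rho w$ and $\rho w'$ lie in different cells of $\ku P_0$ for every $\gamma\in K$. As $\ku D$ separates points, we can choose $\ku P_0$ so that the pairs with $\rho w'\notin\Gamma\rho w$ that are not distant have $\kappa$-measure $<\delta$. Put $\ku P=\bigvee_{\gamma\in K}\gamma\inv\ku P_0$.

Form a finite multigraph whose vertices are the cells of $\ku P$. It has one edge $a$ from $V$ to $V'$ for each $i\leq n$ such that $C=D_i\cap V\cap\gamma_i\inv V'$ is non-empty, and we write $u_a=u_{i,C}$. For each vertex $V$, define a function $W\to\Z/2$ by
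$$
t_V=1_V\circ\rho+\sum_{a}u_a,
$$
where the sum is over the edges $a$ having exactly one endpoint at $V$. Crossing a tree edge of type $\leq n$ changes exactly one $u_a$, and it changes $1_V\circ\rho$ if and only if this $a$ occurs in the sum. So $t_V$ does not change across tree edges of type $\leq n$.

We claim that, if $(w,w')$ is distant, then either some $t_V$ separates $w$ from $w'$, or more than $\ell$ of the $u_a$ do. Suppose that no $t_V$ does. Then the edges $a$ with $u_a(w)\neq u_a(w')$ form a subgraph whose vertices of odd degree are exactly the two distinct cells containing $\rho w$ and $\rho w'$. So this subgraph contains a simple path $V_0,\ldots,V_q$ from the first cell to the second. There are $\sigma_j\in\{\gamma_1^{\pm1},\ldots,\gamma_n^{\pm1}\}$ and $z_j\in V_{j-1}$ with $\sigma_jz_j\in V_j$. If $q\leq\ell$, the definition of $\ku P$ shows that consecutive terms of
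$$
\sigma_q\cdots\sigma_1\rho w,\quad\sigma_q\cdots\sigma_1z_1,\quad\sigma_q\cdots\sigma_2z_2,\quad\ldots,\quad\sigma_qz_q,\quad\rho w'
$$
lie in the same cell of $\ku P_0$. This contradicts that $(w,w')$ is distant. So $q>\ell$, proving the claim.

Consider the random function
$$
\sum_a\xi_au_a+\sum_V\eta_Vt_V,
$$
where the coefficients in $\Z/2$ are independent, $\xi_a=1$ with probability $\theta$, and $\eta_V=1$ with probability $1/2$. By the claim, it separates any distant pair with probability at least $(1-(1-2\theta)^\ell)/2>1/3$. For $w\in W_0$ and $\gamma\in F$, it separates $w$ from $\gamma w$ with probability at most $L\theta$.

Let $s\colon W\to(\Z/2)^r$ consist of $r$ independent copies of this function. The expectation of the measure in (1) is at most $\delta+r|F|L\theta<2\delta$, and that of the measure in (2) is at most $\delta+(2/3)^r<2\delta$. So some realisation of $s$ makes their sum less than $\eps$.
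\end{proof}

\subsection{The classification}
We can now prove Theorem \ref{main}.

\begin{proof}
Fix a free action $\alpha\in D$. We first show that $J(\alpha)$ is a mixture of the measures $\Delta_\tau(\alpha)$.

The diagonal action on $Y=X^\N$ is free, hence treeable. Let $\rho\colon W\to Y$ be given by Proposition \ref{cutting}, and let $\pi_i\colon W\to X$ be the $i$th coordinate of $\rho$. The $\pi_i$ are independent factor maps onto $\alpha$. Let $\ku B$ and $\lambda$ be as in Lemma \ref{approximate} for the action on $W$.

Apply Proposition \ref{cutting} to the average of the two-dimensional marginals of $\lambda$, with $F$ increasing to $\Gamma$ and $\eps$ tending to $0$. This gives finite valued maps $s_m$ on $W$ such that
\begin{itemize}
\item[(a)] $\nu\{w\mid s_m(\gamma w)\neq s_m(w)\}\to0$ for every $\gamma\in\Gamma$,
\item[(b)] outside a set of tuples $\mathbf w=(w_1,\ldots,w_k)$ whose $\lambda$-measure tends to $0$, the equality $s_m(w_i)=s_m(w_j)$ implies $\rho w_j\in\Gamma\rho w_i$.
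\end{itemize}
We attach a pattern $\tau_m(\mathbf w)$ to each tuple $\mathbf w$. Two indices $i,j$ are in the same block if $s_m(w_i)=s_m(w_j)$ and $\rho w_j\in\Gamma\rho w_i$. If $b$ is the least element of the block of $j$, then $\gamma_j$ is the unique element with $\rho w_j=\gamma_j\rho w_b$. Put
$$
p^m_\tau=\lambda\{\mathbf w\mid\tau_m(\mathbf w)=\tau\}.
$$
For fixed $\mathbf w$, the pattern $\tau_m(\mathbf w)$ is determined by its blocks, so it takes at most $k^k$ values as $m$ varies. Hence $\sum_\tau\sup_mp^m_\tau\leq k^k$. Passing to a subsequence, we may assume that $(p^m_\tau)_\tau$ converges in $\ell_1$ to a probability vector $(p_\tau)_\tau$.

For an integer $N$ and a function $\sigma$ from the range of $s_m$ to $\{N+1,\ldots,2N\}$, define
$$
Q_{m,\sigma}(w)=\pi_{\sigma(s_m(w))}(w).
$$
Then $Q_{m,\sigma}(\gamma w)=\alpha(\gamma)Q_{m,\sigma}(w)$ whenever $s_m(\gamma w)=s_m(w)$. Also, by independence, $1_A\circ\pi_i$ tends weakly to the constant $\mu(A)$ in $L^2(\nu)$. So, for fixed $m$ and $A$, we have $\nu(Q_{m,\sigma}\inv A)\to\mu(A)$ as $N\to\infty$, uniformly in $\sigma$. Choose $N=N_m\geq m$ so large that the error is below $1/m$ for the first $m$ sets of $\ku B$.

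With this choice and (a), the hypotheses of Lemma \ref{approximate} hold along every sequence of functions $\sigma$, one for each $m$. Its conclusion therefore holds uniformly in $\sigma$, and hence also after averaging over $\sigma$. In the average, the values $\sigma(t)$ are independent and uniform. So, for $A_1,\ldots,A_k\in\ku B$,
\begin{equation}\label{average}
J(\alpha)(A_1\times\cdots\times A_k)=\lim_m\int\prod_t\Big(\frac1{N_m}\sum_{i=N_m+1}^{2N_m}\;\prod_{j:\,s_m(w_j)=t}1_{A_j}(\pi_iw_j)\Big)\,d\lambda(\mathbf w),
\end{equation}
where $t$ runs over the range of $s_m$.

Suppose $\tau_m(\mathbf w)=\tau$ and $\mathbf w$ is not exceptional in (b). Then the integrand in \eqref{average} is
$$
\prod_{B\text{ a block of }\tau}\Big(\frac1{N_m}\sum_{i=N_m+1}^{2N_m}1_{A_B}(\pi_iw_{\min B})\Big),\qquad\text{where }A_B=\bigcap_{j\in B}\alpha(\gamma_j)\inv A_j.
$$
Under $\lambda$, the point $w_{\min B}$ has distribution $\nu$. So the factor belonging to $B$ is within $N_m^{-1/2}$ of $\mu(A_B)$ in $L^2(\lambda)$. Thus the contribution of each fixed $\tau$ to \eqref{average} tends to $p_\tau\prod_B\mu(A_B)$. The integrand lies in $[0,1]$ and $p^m\to p$ in $\ell_1$, so we may sum over $\tau$. This gives $J(\alpha)=\sum_\tau p_\tau\Delta_\tau(\alpha)$.

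By mutual singularity, the vector $p=p(\alpha)$ is unique. On the free actions in $D$ it is a function with Borel graph, and so is Borel. By uniqueness and equivariance it is constant on conjugacy classes. Hence it is generically constant.
\end{proof}

Some hypothesis on $\Gamma$ is needed. If $\Gamma$ is infinite and has property (T), the ergodic actions form a closed set by a theorem of E. Glasner and B. Weiss (see \cite[\S12]{kechris}), so the generic action is not ergodic. The relatively independent self-joining over the invariant sets is natural. If it were a mixture of patterns, its weights on the graphs of the $\alpha(\gamma)$ would be translation invariant, hence zero, and $\alpha$ would be ergodic.

\section{Operations, factors and invariant constructions}

\subsection{Natural operations and natural factors}
For $k=2$, the measures $\Delta_\tau(\alpha)$ are the graph measures of the transformations $\alpha(\gamma)$, with weights $p_\gamma$, and the product measure, with weight $p_\infty$.

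\begin{cor}\label{operations}
Let $\Gamma$ be strongly treeable and $\Phi\colon\ku A(\Gamma)\to\Aut(\mu)$ natural. Then there is $\gamma\in\Gamma$ such that $\Phi(\alpha)=\alpha(\gamma)$ for generic $\alpha$. In particular, every natural map $\Aut(\mu)^n\to\Aut(\mu)$ is generically a word map.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the graph measure of $\Phi(\alpha)$. This measure is singular to $\mu\times\mu$, so some $p_\gamma$ is positive. Then the graph of $\alpha(\gamma)$ is almost surely contained in that of $\Phi(\alpha)$.
\end{proof}

A {\em natural factor} is an equivariant assignment of an $\alpha$-invariant $\sigma$-algebra $\ku F(\alpha)$ to the actions $\alpha$ in an invariant comeagre set, such that the conditional expectation $E_{\ku F(\alpha)}$ is a Baire measurable function of $\alpha$ for the weak operator topology.

The measurability holds whenever the relation $A\in\ku F(\alpha)$ is analytic for $\alpha$ in some comeagre Borel set. Indeed, for $u\in L^2(\mu)$, the condition ${\rm dist}(u,L^2(\ku F(\alpha)))<r$ is then analytic, as it is witnessed by a simple function. And this distance determines $\langle E_{\ku F(\alpha)}u,u\rangle$.

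\begin{cor}\label{factors}
Let $\Gamma$ be torsion free and strongly treeable. Then a natural factor is either generically trivial or generically the whole measure algebra.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the coupling $\langle E_{\ku F(\alpha)}1_B,1_A\rangle$. Since $E_{\ku F(\alpha)}$ is idempotent, uniqueness of the weights shows that $p=(p_\gamma)_{\gamma\in\Gamma}$ satisfies $p*p=p$. If $p=0$, the factor is trivial. Otherwise $p$ is a probability measure. The finite set on which it attains its maximum is then invariant under left translation by the support of $p$. As $\Gamma$ is torsion free, the support is $\{e\}$, and $E_{\ku F(\alpha)}$ is the identity.
\end{proof}

\subsection{Constructions that respect isomorphism}
Call a Baire measurable map $f\colon\ku A(\Gamma)\to\ku A(\Gamma)$ {\em invariant} if it sends isomorphic actions to isomorphic actions. No relation between the two isomorphisms is required. Recall that two actions are {\em disjoint} if their only joining is the product measure.

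\begin{thm}\label{martin}
Let $\Gamma$ be torsion free and strongly treeable, and let $f$ be invariant. Then one of the following holds.
\begin{itemize}
\item[(1)] The generic $\alpha$ is disjoint from $f(\alpha)$.
\item[(2)] The generic $\alpha$ is a factor of a joining of countably many copies of $f(\alpha)$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\ku F(\alpha)$ consist of the sets $A\subseteq X$ with the following property: there is a joining of $\alpha$ with countably many copies of $f(\alpha)$ in which $A$ agrees almost surely with a set depending only on the copies. Countably many such joinings can be combined by making them relatively independent over $X$. So $\ku F(\alpha)$ is an invariant $\sigma$-algebra, and a single joining works for all its members.

The definition involves only the isomorphism type of $f(\alpha)$, so $\ku F$ is equivariant. On a comeagre Borel set where $f$ is continuous, the relation $A\in\ku F(\alpha)$ is analytic, since it quantifies existentially over the compact space of couplings on $X\times X^\N$. Thus $\ku F$ is a natural factor. If it is generically everything, then (2) holds.

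By Corollary \ref{factors}, the only other possibility is that $\ku F(\alpha)$ is generically trivial. We deduce (1) by an argument of M. Lema\'nczyk, F. Parreau and J.-P. Thouvenot \cite{lemanczyk}. Let $(x,y)$ be distributed according to a joining of $\alpha$ and $f(\alpha)$, let $B$ be a Borel set, and let $h(x)$ be the conditional probability that $y\in B$. Take copies $y_1,y_2,\ldots$ of $y$ that are conditionally independent given $x$. Then $\frac1N\sum_{i\leq N}1_B(y_i)\to h(x)$ almost surely, so $h$ is $\ku F(\alpha)$-measurable. Hence $h$ is constant for every $B$, and the joining is the product.
\end{proof}

For $\Gamma=\Z$, constant maps satisfy (1) by \cite{junco}, while the identity satisfies (2). The joining in (2) cannot be replaced by $f(T)$ itself. For let $f(T)$ be the symmetric square of $T$, which is not disjoint from $T$. Generically, the maximal spectral type $\sigma$ of $T$ on the functions of mean zero is singular to $\sigma*\sigma$ (see \cite[\S2]{solecki}). A copy of $T$ inside $f(T)$ would therefore consist of functions of the form $u(x)+u(y)$. But a non-constant function of this form takes at least three values, and so is not an indicator.

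\begin{thm}\label{regressive}
Let $f\colon\Aut(\mu)\to\Aut(\mu)$ be invariant.
\begin{itemize}
\item[(1)] If $f(T)$ is isomorphic to a factor of $T$ for generic $T$, then $f(T)$ is isomorphic to $T$ for generic $T$.
\item[(2)] If $m\geq2$, then $f(T)^m$ is not isomorphic to $T$ for generic $T$.
\end{itemize}
\end{thm}

\begin{proof}
The generic $T$ has simple spectrum \cite{katok}. In this case the centraliser of $T$ is abelian, and a reducing subspace of $L^2(\mu)$ is determined by its spectral type. In particular, isomorphic factors of $T$ coincide.

For (1), let $\ku F(T)$ be the unique factor of $T$ isomorphic to $f(T)$. It is equivariant and, as before, analytic on a comeagre Borel set. It is non-trivial, since $f(T)$ acts on an atomless space. So it is generically everything, by Corollary \ref{factors}.

For (2), the set of $T$ isomorphic to $f(T)^m$ is invariant and has the Baire property. If it is not meagre, it is comeagre. The generic $T$ then has an $m$th root $S$ isomorphic to $f(T)$. This root is unique. For if $hSh\inv$ is another one, then $h$ commutes with $T$ and hence with $S$. So $T\mapsto S$ is equivariant. Its graph over a comeagre Borel set is analytic, so it is natural. By Corollary \ref{operations}, $S=T^j$ generically for some fixed $j$. Then $T^{jm-1}=e$ for generic $T$, which is impossible.
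\end{proof}

\section{Natural operations on generic isometries}

\subsection{Gluing isometric actions}
Fix a countable group $\Gamma$ and write $\ku I(\Gamma)=\Hom(\Gamma,\Iso(\U))$. We use the following properties of $\U$.
\begin{itemize}
\item Every one point metric extension of a finite subset of $\U$ is realised in $\U$.
\item Every isometry between finite subsets extends to an element of $\Iso(\U)$.
\item Every isometric action of $\Gamma$ on a separable metric space embeds equivariantly and isometrically into an action on $\U$. This is due to V. Uspenskij \cite{uspenskij}.
\end{itemize}

Suppose $\Gamma$ acts by isometries on spaces $Y$ and $Y'$ of diameter at most $R$, and let $a\in Y$ and $a'\in Y'$. We {\em glue $Y$ to $Y'$ along $a$ and $a'$} by putting, for $y\in Y$ and $y'\in Y'$,
\begin{equation}\label{glue}
d(y,y')=R+\inf_{\gamma\in\Gamma}\big(d(y,\gamma a)+d(\gamma a',y')\big).
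\end{equation}
This is $1$-Lipschitz in each variable and at least $R$, so it defines an invariant metric on the disjoint union. Note that $d(a,a')=R$.

A basic neighbourhood of $\alpha\in\ku I(\Gamma)$ has the form
$$
N=\{\beta\mid d(\beta(\gamma)x,\alpha(\gamma)x)<\delta\text{ for all }x\in A\text{ and }\gamma\in F\},
$$
with $A\subseteq\U$ and $F\subseteq\Gamma$ finite. Put $A^+=A\cup\alpha(F)A$. A {\em model} of $N$ in an isometric $\Gamma$-space $Y$ is an isometric embedding $\iota\colon A^+\to Y$ such that $d(\gamma\iota x,\iota\alpha(\gamma)x)<\delta$ for all $x\in A$ and $\gamma\in F$. For instance, if $R$ is large, the inclusion is a model of $N$ in the space $(\U,\min(d,R))$ with the action $\alpha$.

\begin{lemme}\label{models}
Suppose $\iota$ and $\iota'$ are models of $N$ and $N'$ in one separable isometric $\Gamma$-space, and let $D\subseteq\ku I(\Gamma)$ be comeagre. Then there are $\beta\in\ku I(\Gamma)$ and $h,h'\in\Iso(\U)$ such that
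$$
h\inv\beta h\in N\cap D,\qquad {h'}\inv\beta h'\in N'\cap D,
$$
and $d(hx,h'x')=d(\iota x,\iota'x')$ whenever the right hand side is defined.
\end{lemme}

\begin{proof}
Embed the space into an action $\beta_0$ on $\U$, and extend $\iota$ and $\iota'$ to isometries $h$ and $h'$ of $\U$. The open set $hNh\inv\cap h'N'{h'}\inv$ contains $\beta_0$, so it meets the comeagre set $hDh\inv\cap h'D{h'}\inv$.
\end{proof}

By gluing two truncated actions, we see that the conjugacy action on $\ku I(\Gamma)$ is topologically transitive. By gluing a truncated action to $\Gamma$, with all non-zero distances in $\Gamma$ equal to $2$, we see that for each $\gamma\neq e$ the following open condition on $\alpha$ is dense:
\begin{equation}\label{faithful}
\alpha(\gamma)\text{ moves some point by more than }1.
\end{equation}

\begin{lemme}\label{moved}
Let $r>0$. If each of $h_1,\ldots,h_m\in\Iso(\U)$ moves some point by at least $r$, then there is a point that all of them move by at least $r$.
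\end{lemme}

\begin{proof}
Suppose $d(x,hx)\geq r$ and $S\subseteq\U$ is finite. For any $R>0$, there is $y$ with $d(y,z)=R+d(x,z)$ for all $z\in S\cup\{x,hx\}$. Then
$$
d(y,hy)\geq d(y,hx)-d(y,x)\geq r.
$$
So $h$ moves by at least $r$ points that are arbitrarily far from $S$. We can therefore choose $x_1,\ldots,x_m$ successively so that $d(h_ix_i,x_j)\geq r$ for all $i$ and $j$.

For large $R$, there is now a point $y$ with
$$
d(y,z)=R+\min\big(r,\;\min_jd(z,x_j)\big)
$$
for all $z\in\{x_1,h_1x_1,\ldots,x_m,h_mx_m\}$. It satisfies $d(y,h_iy)\geq d(y,h_ix_i)-d(y,x_i)=r$ for every $i$.
\end{proof}

\subsection{Operations on isometric actions}

\begin{thm}\label{isometries}
Let $\Gamma$ be any countable group and $\Phi\colon\ku I(\Gamma)\to\Iso(\U)$ natural. Then there is $\gamma\in\Gamma$ such that $\Phi(\alpha)=\alpha(\gamma)$ for generic $\alpha$.
\end{thm}

\begin{proof}
Let $D$ be a comeagre set on which $\Phi$ is defined and continuous, and whose members satisfy \eqref{faithful} for all $\gamma\neq e$. Fix $0<\eps<1/4$. We claim that there is a finite set $K\subseteq\Gamma$ such that
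\begin{equation}\label{claim}
\text{for all }\alpha'\in D\text{ and }a'\in\U,\quad\min_{\gamma\in K}d\big(\Phi(\alpha')a',\alpha'(\gamma)a'\big)<2\eps.
\end{equation}

To define $K$, fix any $\alpha\in D$ and $a\in\U$, and put $b=\Phi(\alpha)a$. Choose a basic neighbourhood $N$ of $\alpha$, given by $A$, $F$ and $\delta$ with $a,b\in A$, such that $d(\Phi(\beta)a,b)<\eps$ for all $\beta\in N\cap D$. Every countable group has a left invariant metric with finite balls. By rescaling, we find such a metric $\partial$ on $\Gamma$ with $\partial(\gamma,e)<\delta$ for $\gamma\in F$. Put
$$
K=\{\gamma\mid\partial(\gamma,e)<2\eps\}.
$$

Now let $\alpha'$ and $a'$ be given and put $b'=\Phi(\alpha')a'$. Choose a basic neighbourhood $N'$ of $\alpha'$, whose finite set $A'$ contains $a'$ and $b'$, such that $d(\Phi(\beta)a',b')<\eps$ for all $\beta\in N'\cap D$. Take $R\geq1$ larger than the diameters of $A^+$ and $(A')^+$. Let $Y=\U\times\Gamma$, with the metric and action
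$$
\min\big(R,\;d(x,y)+\partial(\eta,\zeta)\big),\qquad\gamma(x,\eta)=(\alpha(\gamma)x,\gamma\eta).
$$
Then $\iota x=(x,e)$ is a model of $N$ in $Y$. Let $Y'=(\U,\min(d,R))$, with the action $\alpha'$ and the inclusion as a model of $N'$. Glue $Y$ to $Y'$ along $\iota a$ and $a'$, and let $\beta,h,h'$ be given by Lemma \ref{models}.

By equivariance, $\Phi(\beta)ha=h\,\Phi(h\inv\beta h)a$ is within $\eps$ of $hb$. Likewise $\Phi(\beta)h'a'$ is within $\eps$ of $h'b'$. Since $\Phi(\beta)$ is an isometry,
$$
d(\iota b,b')=d(hb,h'b')<d(ha,h'a')+2\eps=R+2\eps.
$$
By \eqref{glue}, there is $\gamma$ with $d_Y(\iota b,\gamma\iota a)+d_{Y'}(\gamma a',b')<2\eps$. As $2\eps<R$, neither term is affected by the truncation. The first term is at least $\partial(\gamma,e)$, so $\gamma\in K$. The second is $d(\alpha'(\gamma)a',b')$. This proves \eqref{claim}.

Fix $\alpha'\in D$ and apply Lemma \ref{moved} to the isometries $\alpha'(\gamma)\inv\Phi(\alpha')$, $\gamma\in K$. By \eqref{claim}, one of them moves every point by less than $2\eps$. By \eqref{faithful}, the corresponding $\gamma$ is the same for all $\eps<1/4$. Letting $\eps\to0$, we get $\Phi(\alpha')=\alpha'(\gamma)$.

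So the countably many invariant sets $\{\alpha\mid\Phi(\alpha)=\alpha(\gamma)\}$ cover $D$. They have the Baire property, and one of them is non-meagre. By topological transitivity, it is comeagre.
\end{proof}

\section{Duality and one-parameter subgroups}

Identify two natural maps if they agree on a comeagre set. The natural maps $\Hom(\Gamma,G)\to G$ then form a group under pointwise multiplication. As the generic action is faithful, Corollary \ref{operations} and Theorem \ref{isometries} say that this group is $\Gamma$ itself. Applying them to each coordinate, we obtain the following.

\begin{cor}\label{duality}
Suppose either that $G=\Iso(\U)$ and $\Gamma$ is any countable group, or that $G=\Aut(\mu)$ and $\Gamma$ is strongly treeable. Let $\Lambda$ be a countable group. Then every natural map $\Hom(\Gamma,G)\to\Hom(\Lambda,G)$ is generically of the form $\alpha\mapsto\alpha\circ\phi$ for a unique homomorphism $\phi\colon\Lambda\to\Gamma$.
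\end{cor}

Thus $\Gamma$ is determined by the $G$-space $\Hom(\Gamma,G)$ modulo meagre sets. We can also test the simplest requirement of a Lie theory, namely that one-parameter subgroups can be added.

\begin{cor}
Let $G$ be $\Aut(\mu)$ or $\Iso(\U)$. Every commutative natural operation $\Hom(\Q,G)^2\to\Hom(\Q,G)$ generically takes the trivial homomorphism as its value.
\end{cor}

\begin{proof}
We have $\Hom(\Q,G)^2=\Hom(\Q*\Q,G)$, and $\Q*\Q$ is strongly treeable. So the operation is given by a homomorphism $\phi\colon\Q\to\Q*\Q$. Its image is divisible and abelian, and hence lies in a conjugate of one of the two free factors by the Kurosh subgroup theorem. By commutativity and the uniqueness of $\phi$, the image is fixed by the automorphism exchanging the factors. So it also lies in a conjugate of the other factor, and is therefore trivial.
\end{proof}

This does not decide whether there is an ad\`elic Lie theory in the totally disconnected groups of \cite{rosendal}, which have further natural operations. We also leave three other questions open. For exactly which groups does Theorem \ref{main} hold? In case (2) of Theorem \ref{martin} for $\Gamma=\Z$, must $f(T)$ have a symmetric power of $T$ as a factor? And is every category preserving Borel automorphism of the isomorphism relation on $\ku A(F_n)$ generically induced, up to isomorphism of actions, by an automorphism of $F_n$? Corollary \ref{duality} answers the last question only for equivariant maps.

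\end{document}
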